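\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Av}{Av}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}

\title{Conjugacy separability of Picard modular groups\\ of prime power level}
\author{Claude}
\date{Autonomous unpublished manuscript}

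\begin{document}
\maketitle

\begin{abstract}
We prove that the Picard modular groups in $\SU(n,1)$ of prime power level $q\ge 3$ are conjugacy separable, for every $n\ge 2$ and every imaginary quadratic field.
This confirms a conjecture of Zalesskii for these groups.
We also show that an element of infinite order survives in the rational homology of a congruence subgroup, unless one of its powers is a transvection.
\end{abstract}

\tableofcontents

\section{Introduction}

An element $\gamma$ of a group $\Gamma$ is \emph{conjugacy distinguished} if every element which is conjugate to $\gamma$ in all finite quotients of $\Gamma$ is conjugate to $\gamma$ in $\Gamma$.
The group is \emph{conjugacy separable} if all its elements have this property.
In this note we study conjugacy separability for the non-uniform arithmetic lattices in $\SU(n,1)$.

Congruence quotients see only the genus of an element, and a genus may contain many conjugacy classes.
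For example, $\SL_3(\Z)$ is not conjugacy separable \cite{Stebe}.
Zalesskii conjectured that arithmetic groups which fail the congruence subgroup property are conjugacy separable (see \cite{Banff} and \cite{CRZ}).
This is known for the Bianchi groups \cite{CZ} and for the standard arithmetic lattices in $\SO(n,1)$ \cite{CRZ}.
Those groups virtually embed in right-angled Artin groups.
The Picard modular groups also fail the congruence subgroup property, since they have congruence subgroups with infinite abelianization \cite{Kazhdan, Shimura, BW}.
However, they contain Heisenberg groups, so they have no such embedding.
We have found no proof in the literature that any of them is conjugacy separable.

\paragraph{Notation.}
Let $E=\Q(\sqrt{-D})\subset\C$ be an imaginary quadratic field.
Let $V$ be a vector space over $E$ with a Hermitian form $h$ of signature $(n,1)$, linear in the first variable, where $n\ge 2$.
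Put $G=\SU(V)$, and let $\cH$ be the ball of negative lines in $V\otimes\R$.
The non-uniform arithmetic lattices in $\SU(n,1)$ are, up to conjugacy and commensurability, the arithmetic subgroups of such groups $G$.

A \emph{congruence subgroup} $\Gamma$ is the intersection of $G(\Q)$ with a compact open subgroup $\bar\Gamma$ of $G(\A_f)$.
By strong approximation $\bar\Gamma$ is the closure of $\Gamma$.
It is a quotient of the profinite completion $\hat\Gamma$.

Call an $\cO_E$-lattice $L\subset V$ \emph{nearly unimodular} if each completion $L_\ell$ is unimodular, except that at an inert prime $\ell$ it may instead be the orthogonal sum of a unimodular lattice and the span of a vector of norm $\ell$.
By the classification of local Hermitian spaces, every $V$ contains such a lattice.
The classical example is $\cO_E^{n+1}$ with the form $\mathrm{diag}(1,\ldots,1,-1)$.
The \emph{Picard modular group of level $q$} is
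\[
	\Gamma(q)=\{g\in G(\Q) : gL=L,\ (g-1)L\subset qL\}.
\]

A unipotent element $\gamma\ne1$ of $G(\Q)$ is \emph{vertical} if it is a transvection, and \emph{horizontal} otherwise.
An element of infinite order in a congruence subgroup is either loxodromic or has a unipotent power.

\paragraph{Statement of results.}
Our main result is the following.

\begin{theorem}
	\label{thm:main}
	Let $L$ be nearly unimodular and let $q\ge3$ be a prime power.
	Then $\Gamma(q)$ is conjugacy separable.
\end{theorem}

Thus $\SU(n,1;\cO_E)$ is virtually conjugacy separable, and every commensurability class of non-uniform arithmetic lattices in $\SU(n,1)$ contains conjugacy separable groups.
The hypothesis on the level is needed only for the vertical elements.

\begin{theorem}
	\label{thm:elements}
	Let $\Gamma$ be any congruence subgroup of $G(\Q)$, and let $\gamma\in\Gamma$ be an element of infinite order with no vertical power.
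	Then $\gamma$ is conjugacy distinguished in $\Gamma$.
\end{theorem}

The finite quotients which prove Theorem~\ref{thm:elements} come from periods of holomorphic $1$-forms.
In particular we must show that these periods do not all vanish.

\begin{theorem}
	\label{thm:retract}
	For $\gamma$ as in Theorem~\ref{thm:elements}, there is a congruence subgroup $\Delta$ and a homomorphism $\Delta\to\Z$ which is non-zero on $\Delta\cap\langle\gamma\rangle$.
\end{theorem}

Theorem~\ref{thm:retract} fails for a vertical element, because in any arithmetic group one of its powers is a commutator.
We detect vertical elements instead in the centres of two-step nilpotent quotients, which arise from linear relations between cup products.
Stover and Toledo \cite{ST} used quotients of this kind to prove residual finiteness of central extensions of lattices; see \cite{Hill} for recent work on those extensions and their multiplier systems.

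For loxodromic elements we calculate a mean square of periods.
The plan of averaging over a modulus, and then controlling the off-diagonal terms by a Diophantine argument, follows Rohrlich's work on $L$-values \cite{Ro84}.
So does the use of moduli for which a given unit has small order \cite{Ro89}.

\paragraph{Further comments and questions.}
We do not prove Zalesskii's conjecture for every non-uniform lattice in $\SU(n,1)$.
Non-congruence subgroups and elements of finite order are not treated.
Nor are vertical elements and their roots at a general congruence level.
The invariant which we attach to a vertical element determines its cusp only up to an element of $\prod_\ell\{\pm1\}$.
At prime power level this ambiguity is harmless.
It would be interesting to know whether some finite quotient removes it at other levels.

\paragraph{Organization of the paper.}
In Section~\ref{sec:background} we recall the theta $1$-forms on $\cH$ and calculate their products.
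Section~\ref{sec:parabolic} treats the elements with a unipotent power.
Section~\ref{sec:periods} contains the mean square calculation for closed geodesics.
In Section~\ref{sec:conclusion} we apply it to loxodromic elements and complete the proofs of the three theorems.

\section{Background on theta forms}
\label{sec:background}

In this section we construct closed holomorphic $1$-forms from the Weil representation, as in \cite{Kazhdan}, \cite{Shimura} and \cite[Chapter VIII]{BW}.
We then show that their periods are invariants of conjugacy in $\hat\Gamma$.

\subsection{The Weil representation}

Fix a positive $c\in\Q\sqrt D$.
Then $B=c\cdot\mathrm{Im}\,h$ is a rational symplectic form on $V$.
Let $\psi$ be the character of $\A/\Q$ equal to $e^{2\pi ix}$ on $\R$.
The Heisenberg representation consists of unitary operators $\rho(x)$, for $x\in V(\A)$, satisfying
\[
	\rho(x)\rho(y)=\psi\big(\tfrac12B(x,y)\big)\rho(x+y),
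	\qquad
	\rho(y)^{-1}\rho(x)\rho(y)=\psi\big(B(x,y)\big)\rho(x).
\]
We write $\cS_\infty\otimes\cS_f$ for its space of smooth vectors and $\Theta$ for the theta distribution \cite{Weil}.
We shall use the following standard facts.
\begin{itemize}
	\item
	The matrix coefficients of $\cS_\infty$ are Schwartz functions on $V\otimes\R$.
	Those of $\cS_f$ span $C_c^\infty(V(\A_f))$.
	\item
	Poisson summation in the Schr\"odinger model gives
	\begin{equation}
		\label{eqn:poisson}
		\Theta(f\otimes\Phi)\,\overline{\Theta(f'\otimes\Phi')}
		=\sum_{v\in V}\langle\rho(v)f,f'\rangle\,\langle\rho(v)\Phi,\Phi'\rangle .
	\end{equation}
	\item
	There is a unitary action of $\U(V)(\A)$ on $\cS_\infty\otimes\cS_f$, such that $g\rho(x)g^{-1}=\rho(gx)$ and $\Theta$ is invariant under $\U(V)(\Q)$ (see \cite[Proposition 3.1.1]{GR}).
	We are free to twist this action by an automorphic character of the determinant.
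\end{itemize}

\subsection{One-forms and their products}

Choose a basis $e_0,\ldots,e_n$ of $V\otimes\R$ in which $h=\mathrm{diag}(-1,1,\ldots,1)$, and represent the points of $\cH$ by the vectors $z=e_0+\sum z_ie_i$.
We realize $\cS_\infty$ in the Fock space.
This is the completion of $\C[u_0,\ldots,u_n]$ in which $\|1\|=1$ and $\partial_i=\partial/\partial u_i$ is adjoint to $u_i$.
Here
\[
	\rho(v)=\exp\big(\sqrt{\pi c}\,(A-A^*)\big),\qquad A=\bar v_0u_0+v_1u_1+\cdots+v_nu_n .
\]
Write $z\cdot u=\sum_{i\ge1}z_iu_i$, and define an $\cS_\infty$-valued closed holomorphic $1$-form on $\cH$ by
\[
	\Xi=dF=e^{u_0\,z\cdot u}\sum_{i\ge1}u_i\,dz_i,
	\qquad\text{where } F=\frac{e^{u_0\,z\cdot u}-1}{u_0}.
\]
The element of $\mathfrak{su}(n,1)$ which exchanges $e_0$ and $e_1$ and kills the other basis vectors acts on the Fock space by $u_0u_1-\partial_0\partial_1$.
It acts on $\cH$ by the vector field $\partial_{z_1}-z_1\sum z_j\partial_{z_j}$.
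The two results of applying these operators to $F$ differ by the constant $u_1$.
As the basis $e_1,\ldots,e_n$ varies, such elements generate $\mathfrak{su}(n,1)$.
Hence $g^*\Xi=g\Xi$ for all $g\in G(\R)$.
The centre of $\U(n,1)$ multiplies $\Xi$ by a character.
After a twist we may therefore assume that $g^*\Xi=g\Xi$ for all $g\in\U(n,1)$.

For $\Phi\in\cS_f$ put $\alpha_\Phi=\Theta(\Xi\otimes\Phi)$.
Then
\begin{equation}
	\label{eqn:equivariance}
	g_*\alpha_\Phi=\alpha_{g\Phi}\qquad\text{for } g\in\U(V)(\Q).
\end{equation}
So $\alpha_\Phi$ lies in the space $\cA$ of closed holomorphic $1$-forms which are invariant under some congruence subgroup.
Let $\cP$ be the span of the forms $\alpha\wedge\bar\alpha'$ with $\alpha,\alpha'\in\cA$.

For $v\in V$ put $R_v(z)=|h(z,v)|^2/|h(z,z)|$.
Define a $(1,1)$-form $\kappa_c(v)$ by
\[
	\langle\rho(v)\Xi,\Xi\rangle=e^{-\pi c\,h(v,v)/2}\,\kappa_c(v).
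\]
This is the form of Kudla and Millson \cite{KM}, and it satisfies $g_*\kappa_c(v)=\kappa_c(gv)$.
At the origin, the Fock model gives
\begin{equation}
	\label{eqn:kappa}
	\kappa_c(v)=e^{-\pi cR_v}\Big(\sum dz_i\wedge d\bar z_i-\pi c\sum_{i,j\ge1}\bar v_iv_j\,dz_i\wedge d\bar z_j\Big).
\end{equation}
It follows that $\kappa_c(v)=\partial(e^{-\pi cR_v}\bar\partial\log R_v)$ wherever $R_v\ne0$.
Regarding $c$ as a real variable, we obtain
\begin{equation}
	\label{eqn:transgression}
	\frac{\partial}{\partial c}\kappa_c(v)=-\pi\,d\big(e^{-\pi cR_v}\,\bar\partial R_v\big).
\end{equation}
For $\phi\in C_c^\infty(V(\A_f))$ define
\[
	\omega(c,\phi)=\sum_{v\in V}\phi(v)\,e^{-\pi c\,h(v,v)/2}\,\kappa_c(v).
\]
If $\phi(v)=\langle\rho(v)\Phi,\Phi'\rangle$, then this equals $\alpha_\Phi\wedge\bar\alpha_{\Phi'}$ by (\ref{eqn:poisson}).
Therefore $\omega(c,\phi)\in\cP$ for every $\phi$ and every positive $c\in\Q\sqrt D$.

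\subsection{Periods}

For $\gamma$ in a congruence subgroup and $\alpha\in\cA$, define
\[
	P_\gamma(\alpha)=\frac1m\int_z^{\gamma^mz}\alpha,
\]
where $m>0$ is chosen so that $\gamma^m$ fixes $\alpha$.
This is independent of $m$ and $z$.

The following notation will be used in the rest of the paper.
We let $\Gamma$ be a congruence subgroup, and we let $\gamma_1,\gamma_2\in\Gamma$ satisfy
\[
	\hat k\gamma_1\hat k^{-1}=\gamma_2,\qquad \hat k\in\hat\Gamma .
\]
We write $k$ for the image of $\hat k$ in $\bar\Gamma$.
Our task is to show that $\gamma_1$ and $\gamma_2$ are conjugate in $\Gamma$.

The action of $\Gamma$ on $\cA$ and $\cP$ extends by continuity to $\bar\Gamma$.
We have $k\alpha_\Phi=\alpha_{k\Phi}$ and $k\,\omega(c,\phi)=\omega(c,\phi\circ k^{-1})$.
If $\Delta$ is a normal congruence subgroup of $\Gamma$, then $\hat k\in\delta\hat\Delta$ for some $\delta\in\Gamma$.
The element $k$ acts on $\Delta$-invariant forms as $\delta_*$, and
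\begin{equation}
	\label{eqn:Delta}
	\gamma_1^m \text{ and } \delta^{-1}\gamma_2^m\delta \text{ are conjugate in } \hat\Delta
	\text{ whenever } \gamma_1^m\in\Delta .
\end{equation}

\begin{lemma}
	\label{lem:period}
	We have $P_{\gamma_2}(k\alpha)=P_{\gamma_1}(\alpha)$ for all $\alpha\in\cA$.
\end{lemma}

\begin{proof}
	Choose $\Delta$ fixing $\alpha$.
	Integration of $\alpha$ is a homomorphism $\Delta\to\C$.
	The abelianization of $\Delta$ is finitely generated, hence residually finite, so the two elements in (\ref{eqn:Delta}) have the same image in it.
\end{proof}

\section{Parabolic elements}
\label{sec:parabolic}

In this section we attach to each unipotent element a linear functional on $\cP$.
We show that the restriction of this functional to exact forms is a profinite invariant, and that it remembers the rational structure of the cusp.

\subsection{Constant terms}

Let $\gamma\ne1$ be unipotent.
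The image of the highest non-zero power of $\gamma-1$ is an isotropic line $Ee$.
Choose an isotropic $e'\in V$ with $h(e,e')=1$.
We identify the positive definite space $W=e^\perp/Ee$ with $\{e,e'\}^\perp$.
Let $N$ be the Heisenberg group of isometries which fix $e$ and act trivially on $W$.
Each $\nu\in N(\Q)$ has a translation part $w(\nu)\in W$, the class of $\nu e'-e'$.
The element $\gamma$ lies in $N(\Q)$, and is vertical exactly when $w(\gamma)=0$.

Represent the points of $\cH$ as $\zeta e+w+e'$, with $2\,\mathrm{Re}\,\zeta+h(w,w)<0$.
Let $\alpha\in\cA$ be invariant under $\Delta$.
Commutators have finite index in the centre of $\Delta\cap N$, so the periods of $\alpha$ vanish on this centre.
A primitive of $\alpha$ therefore has an expansion $\sum_{j}F_j(w)e^{ja\zeta}$ for some $a>0$.
For $j\ne0$ the function $|F_j(w)|e^{-ja\,h(w,w)/2}$ is periodic under a lattice in $W\otimes\R$, so $F_j=0$ for $j<0$.
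The form $dF_0$ is periodic, so it is a complex linear form $\alpha^0$ on $W\otimes\R$.
Thus
\begin{equation}
	\label{eqn:constant term}
	P_\nu(\alpha)=\alpha^0(w(\nu))\qquad\text{for }\nu\in N(\Q).
\end{equation}
For $w\in W$ and $\omega\in\cP$, let $I_w(\omega)$ be the limit as $y\to\infty$ of $\omega(\partial_w,\bar\partial_w)$ at the point $-ye+e'$.
The expansion above shows that
\[
	I_w(\alpha\wedge\bar\alpha')=\alpha^0(w)\,\overline{\alpha'^{\,0}(w)}.
\]

\begin{lemma}
	\label{lem:cusp}
	Put $\phi^0(v)=\int_{E\otimes\A_f}\phi(v+\mu e)\,d\mu$.
	For a suitable Haar measure, independent of $c$, we have
	\[
		I_w(\omega(c,\phi))=\sum_{v\in W}\phi^0(v)\Big(\frac{h(w,w)}{c}-\pi|h(w,v)|^2\Big)e^{-\pi c\,h(v,v)/2}.
	\]
\end{lemma}

\begin{proof}
	Apply (\ref{eqn:kappa}) with $e_0=(-ye+e')/\sqrt{2y}$.
	The tangent vector $\partial_w$ corresponds to $w/\sqrt{2y}$.
	Writing the vectors of $V$ as $v+\mu e+\mu'e'$, we find that $\omega(c,\phi)(\partial_w,\bar\partial_w)$ equals
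	\[
		\frac1{2y}\sum_{v,\mu,\mu'}\phi(v+\mu e+\mu'e')\big(h(w,w)-\pi c|h(w,v)|^2\big)
		e^{-\frac{\pi c}2\left(h(v,v)+|\mu|^2/y+y|\mu'|^2\right)}.
	\]
	The terms with $\mu'\ne0$ tend to zero exponentially.
	The sum over $\mu$ is a Riemann sum for $\int_\C e^{-\pi c|\mu|^2/2y}d\mu=2y/c$, with periodic weights whose mean is $\phi^0(v)$.
\end{proof}

We now define a functional $J_\gamma$ on $\cP$.
If $\gamma$ is horizontal, put $J_\gamma=I_{w(\gamma)}$.
If $\gamma$ is vertical, choose a non-zero $w\in W$ and elements $\nu,\nu'\in N(\Q)$ with translation parts $w$ and $\sqrt{-D}\,w$.
Then $[\nu,\nu']=\gamma^r$ for some $r\in\Q^\times$, and we put $J_\gamma=r^{-1}I_w$.

\begin{lemma}
	\label{lem:exact}
	Suppose that $\gamma_1\ne1$ is unipotent, and that $\omega\in\cP$ is exact on some congruence quotient of $\cH$.
	Then $J_{\gamma_2}(k\omega)=J_{\gamma_1}(\omega)$.
\end{lemma}

\begin{proof}
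	In the horizontal case this follows from Lemma~\ref{lem:period} and (\ref{eqn:constant term}), even if $\omega$ is not exact.

	Assume that $\gamma_1$ is vertical and write $\omega=\sum\alpha_i\wedge\bar\alpha_i'$.
	Choose a torsion-free normal congruence subgroup $\Delta$ which fixes all these $1$-forms, and such that $\omega$ is exact on $\Delta\backslash\cH$.
	Put $\Delta_2=[\Delta,\Delta]$ and $\Delta_3=[\Delta,\Delta_2]$.
	There is an exact sequence
	\[
		H_2(\Delta,\Z)\to\textstyle\bigwedge^2(\Delta/\Delta_2)\to\Delta_2/\Delta_3\to0,
	\]
	whose first map is dual to the cup product and whose second map is the commutator \cite{Sullivan}.
	Since $\omega$ is exact, we obtain a homomorphism $\lambda:\Delta_2/\Delta_3\to\C$ with
	\[
		\lambda([x,y])=\sum_i\Big(P_x(\alpha_i)\overline{P_y(\alpha_i')}-P_y(\alpha_i)\overline{P_x(\alpha_i')}\Big).
	\]
	Let $\gamma$ be any vertical element.
	In the notation above $[\nu^M,\nu'^M]=\gamma^{rM^2}$, so (\ref{eqn:constant term}) gives
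	\[
		\lambda(\gamma^m)=-2m\sqrt{-D}\,J_\gamma(\omega)
	\]
	for all sufficiently divisible $m$.
	For such $m$, the two elements in (\ref{eqn:Delta}) are central in the residually finite group $\Delta/\Delta_3$, and hence are equal in that group.
	Therefore $J_{\gamma_1}(\omega)=J_{\delta^{-1}\gamma_2\delta}(\omega)=J_{\gamma_2}(k\omega)$.
\end{proof}

\subsection{Recovering the cusp}

Suppose that $\gamma_1\ne1$ is unipotent, and let $e_i,e_i',W_i,N_i$ be the data attached to $\gamma_i$.
The element $k$ induces an isometry $W_1(\A_f)\to W_2(\A_f)$.

\begin{proposition}
	\label{prop:rational}
	This isometry takes $W_1$ onto $W_2$.
\end{proposition}

\begin{proof}
	Fix $\phi\in C_c^\infty(V(\A_f))$, and a torsion-free congruence subgroup $\Delta$ fixing $\phi$.
	By Lemma~\ref{lem:exact}, there is a compact $2$-cycle $Z$ in $\Delta\backslash\cH$, with complex coefficients, such that
	\[
		J_{\gamma_1}(\omega)-J_{\gamma_2}(k\omega)=\int_Z\omega
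		\qquad\text{for all $\Delta$-invariant }\omega\in\cP.
	\]
	Fix a rational number $m>0$.
	Let $\phi_M$ be the restriction of $\phi$ to the set where $h(v,v)\in m+M!\,\hat\Z$, extended by zero.
	This function is still $\Delta$-invariant.
	Take $\omega=\omega(c,\phi_M)$, let $M\to\infty$, and multiply by $e^{\pi cm/2}$.
	By Lemma~\ref{lem:cusp} and dominated convergence, we obtain
	\[
		\frac{S_1(\phi)-S_2(\phi\circ k^{-1})}{c}+\text{constant}
		=\int_Z\ \sum_{h(v,v)=m}\phi(v)\,\kappa_c(v).
	\]
	Here $S_i$ is a fixed non-zero multiple of the measure $\phi\mapsto\sum\phi^0(v)$, the sum being over the vectors of norm $m$ in $W_i$.

	By (\ref{eqn:transgression}) the right hand side is independent of $c$.
	Hence $S_1(\phi)=S_2(\phi\circ k^{-1})$ for every $\phi$, and so $k$ takes the support of $S_1$ onto that of $S_2$.
	Since $W_i$ is definite, its vectors of norm $m$ form a closed discrete subset of $W_i(\A_f)$.
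	The support of $S_i$ is the preimage of this subset in $e_i^\perp\otimes\A_f$.
	As $m$ is arbitrary, the result follows.
\end{proof}

Let $g\in\U(V)(\Q)$ take $e_1$ to $e_2$ and $e_1'$ to $e_2'$, and act on $W_1$ by the isometry just found.
Then $g^{-1}k$ acts trivially on $W_1(\A_f)$ and multiplies $e_1$ by a finite id\`ele $a$ of $E$.
By rescaling $e_2$ we may multiply $a$ by any element of $E^\times$.
If $a=1$ then $g^{-1}k\in N_1(\A_f)$.
In that case, strong approximation for $N_1$ gives
\begin{equation}
	\label{eqn:k unipotent}
	k=\delta\nu,\qquad \delta\in\Gamma,\quad \nu\in\overline{\Gamma\cap N_1}.
\end{equation}
(The element $\delta$ lies in $\Gamma$ because it is rational and lies in $\bar\Gamma$.)

\begin{proposition}
	\label{prop:horizontal}
	If $\gamma_1$ has a horizontal power, then $\gamma_1$ and $\gamma_2$ are conjugate in $\Gamma$.
\end{proposition}

\begin{proof}
	Apply the discussion above to horizontal powers $\gamma_i^m$.
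	The endomorphisms $\gamma_i^m-1$ induce non-zero rational maps $W_i\to Ee_i$, which are intertwined by $k$.
	Hence $a\in E^\times$, and we may assume (\ref{eqn:k unipotent}).

	The elements $\gamma_1$ and $\delta^{-1}\gamma_2\delta=\nu\gamma_1\nu^{-1}$ both lie in the polycyclic group $\Pi=\langle\gamma_1\rangle\cdot(\Gamma\cap N_1)$.
	Every subgroup of finite index in the unipotent group $\Gamma\cap N_1$ is open in the congruence topology.
	Approximating $\nu$, we see that our two elements are conjugate in every finite quotient of $\Pi$.
	Polycyclic groups are conjugacy separable \cite{Rem, Formanek}, so they are conjugate in $\Pi$.
\end{proof}

\begin{proposition}
	\label{prop:vertical}
	Let $\Gamma=\Gamma(q)$ be as in Theorem~\ref{thm:main}.
	If $\gamma_1$ is vertical, then $\gamma_1$ and $\gamma_2$ are conjugate in $\Gamma$.
\end{proposition}

\begin{proof}
	The map $\gamma_i-1$ is a multiple of $h(\,\cdot\,,e_i)e_i$ by an element of $E^\times$, so $a\bar a\in\Q^\times$.
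	Also $a/\bar a=\det(g^{-1}k)\in E^\times$.
	Hence $a^2$ is an element of $E$ which is a square at every finite place, and is therefore a square in $E$.
	After rescaling we may assume that $a^2=1$.
	The rational number $a\bar a$ is then $1$, as one sees at an inert prime.
	It follows that $a=\bar a$, so $a\in\prod_\ell\{\pm1\}$.
	Changing the sign of $e_2$ if necessary, we may assume that $a_\ell=1$ at the unique prime $\ell$ dividing $q$.

	Consider a prime with $a_\ell=-1$, and let $x$ generate $L_\ell\cap E_\ell e_1$.
	There is a $y\in L_\ell$ with $h(x,y)=1$.
	This is clear if $L_\ell$ is unimodular.
	Otherwise, the component of $x$ in the unimodular summand must be primitive, or else $h(x,x)$ would have valuation $1$.
	The span of $x$ and $y$ is unimodular, and so is an orthogonal summand of $L_\ell$.
	Let $\iota_\ell$ act by $-1$ on this summand and by $1$ on its complement.
	At the other primes put $\iota_\ell=1$.

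	The element $\iota=(\iota_\ell)$ lies in $\bar\Gamma$ and commutes with $\gamma_1$, and we have $g^{-1}k\iota\in N_1(\A_f)$.
	As in (\ref{eqn:k unipotent}) we may write $k\iota=\delta\nu$.
	Since $\gamma_1$ is central in $N_1$, we get $\gamma_2=\delta\gamma_1\delta^{-1}$.
\end{proof}

\section{Periods along closed geodesics}
\label{sec:periods}

In this section $\gamma$ is a loxodromic element of a congruence subgroup, with no eigenvalue equal to a non-trivial root of unity.
We prove that its period functional is non-zero, and we find the elements of its ad\`elic centralizer which preserve that functional up to a scalar.

\subsection{The torus of a geodesic}

The element $\gamma$ is semisimple.
It has two eigenvalues $\lambda,\bar\lambda^{-1}$ off the unit circle, and its other eigenspaces are positive definite.
Each irreducible factor over $E$ of its characteristic polynomial has a unit of $\cO_E$ as constant term.
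So $\lambda$ and $\bar\lambda^{-1}$ are roots of the same factor, and by Kronecker's theorem all the other factors have the single root $1$.
Therefore $V=V_0\perp V_1$, where $V_1=\ker(\gamma-1)$ is positive definite, and $V_0$ has dimension one over the field $K=E[\gamma|_{V_0}]$.

Put $r=[K:E]\ge2$.
Let $*$ be the adjoint involution of $K$ and let $K^+$ be its fixed field.
We identify $V_0$ with $K$.
Then $h(x,y)=\Tr_{K/E}(\theta xy^*)$, where $\theta\in K^+$ is positive at every real place.
Let $T$ be the torus $\{x:xx^*=1\}$, and write $T(\hat\Z)$ for the maximal compact subgroup of $T(\A_f)$.
As $T(\R)$ is the product of $\C^\times$ and a compact group, $\langle\gamma\rangle$ has finite index in the group of units $\cE=T(\Q)\cap T(\hat\Z)$.

The Heisenberg representation and $\Theta$ are tensor products over $V_0$ and $V_1$, and $\U(V_i)$ acts on the corresponding factor.
On the ball of $V_0$, the form $\Xi$ is the product of the form for $V_0$ and the vector $1$ in the Fock space of $V_1$.
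Hence
\begin{equation}
	\label{eqn:factor}
	P_\gamma(\alpha_{\Phi\otimes\Phi_1})=P(\Phi)\cdot\Theta(1\otimes\Phi_1),
	\qquad
	P(\Phi)=\Av_j\,\Theta(f\otimes\gamma^j\Phi).
\end{equation}
Here $\Av$ denotes the average, in this case over a period, and $f$ is the integral of $\Xi$ over a fundamental segment of the axis of $\gamma$.
For the rest of this section $\cS_\infty$, $\cS_f$ and $\Theta$ refer to $V_0$.

Write the axis as $z_1=\tanh\sigma$, and let $\gamma$ translate $\sigma$ by $l>0$.
The formula for $\Xi$ shows that its values on $\partial_\sigma$ at $\sigma$ and at $\sigma'$ have inner product $\cosh^{-2}(\sigma-\sigma')$.
Every $\tau\in T(\R)$ translates the axis, so
\begin{equation}
	\label{eqn:variance}
	\sum_{j\in\Z}\langle\tau\gamma^jf,f\rangle=l\int_\R\frac{d\sigma}{\cosh^2\sigma}=2l .
\end{equation}

The aim of the section is the following result.

\begin{proposition}
	\label{prop:torus}
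	The functional $P$ is non-zero.
	If $t\in T(\A_f)$ and $P\circ t$ is a multiple of $P$, then $t\in T(\Q)\cdot\overline{\langle\gamma\rangle}$.
\end{proposition}

We fix $t\in T(\A_f)$.
The space $\cS_f$ is a restricted tensor product of spaces $\cS_w$ over the finite places of $K^+$.
Choose a finite set $\Sigma_0$ of rational primes, containing $2$ and those ramified in $K$, such that at every place $w$ not above $\Sigma_0$ the following hold.
The id\`ele $t$ is a unit, the lattice $\cO_{K,w}$ is self-dual for $B$, and $\cS_w$ has a unit vector $\Phi_w^\circ$ fixed by $\rho(\cO_{K,w})$ and by the units of $T_w$.
The function $\langle\rho(x)\Phi^\circ_w,\Phi^\circ_w\rangle$ is then the characteristic function of $\cO_{K,w}$.

\subsection{A sequence of moduli}

We shall choose $\beta=\beta_s\in\cO_K$, for large integers $s$, with the following properties.
The elements $\beta$ and $\beta^*$ are coprime; $b=\beta\beta^*$ is a rational integer tending to infinity; and all conjugates of $\beta$ have absolute value $\asymp\sqrt b$.
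We write $m$ for the order of $\gamma$ modulo $b$.
Implied constants will never depend on $s$.

If $r\ge3$, choose a prime $p\notin\Sigma_0$ which splits in $E$, and a generator $\varpi$ of a principal power of a prime of $E$ above $p$.
Put $\beta=\varpi^s$.

If $r=2$, then $\gamma+\gamma^{-1}\in\Z$ because $\det\gamma=1$.
So $\Q(\gamma)$ is a real quadratic field, on which $*$ acts non-trivially.
Embed it in $\Q(\cos\frac{2\pi}\mu)$, where $\mu$ has at least two prime factors, and let $\Psi$ be the minimal polynomial of $2\cos\frac{2\pi}\mu$ over $\Q(\gamma)$.
Put
\[
	\beta=\Psi\big(\gamma^{s!}+\gamma^{-s!}\big).
\]
Up to a power of $x$, the product $(\Psi\Psi^*)(x+x^{-1})$ is the $\mu$-th cyclotomic polynomial, whose value at $1$ is $1$.
It follows that $b$ is eventually coprime to any given integer.
In particular $b$ is eventually coprime to the resultant of $\Psi$ and $\Psi^*$, so $\beta$ and $\beta^*$ are coprime.
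Moreover $b$ divides $\gamma^{\mu\cdot s!}-1$, so $m\ll\log b$.

For $\xi\in K$, let $|\xi|$ be the largest absolute value of a conjugate of $\xi$.
Let $\Omega$ be the coset $t\langle\gamma\rangle$ in $(\cO_K/b)^\times$; it has $m$ elements.
For $g\in\Omega$ put
\[
	\Lambda_g=\{(\xi,\eta)\in\cO_K^2:\eta\equiv g\xi\bmod b\},
\]
and let $H(g)$ be the least value of $\max(|\xi|,|\eta|)$ on $\Lambda_g\setminus\{0\}$.
We shall repeatedly use the fact that an algebraic integer $\xi$, divisible by a rational integer larger than $|\xi|$, is zero.
For instance $gg^*=1$, so a vector of $\Lambda_g$ of length less than $\sqrt{b/2}$ satisfies $\xi\xi^*=\eta\eta^*$.

\begin{lemma}
	\label{lem:count}
	For large $s$ and all $M\ge1$, the number of $g\in\Omega$ with $H(g)\le M$ is $O(M^{r-1})$.
\end{lemma}

\begin{proof}
	Suppose first that $r\ge3$, so $b$ is a power of $p$.
	The order of $\gamma$ modulo $p^j$, and modulo $\mathfrak p^j$ for any prime $\mathfrak p\mid p$ of $K$, is $\asymp p^j$.
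	If $b\le2M^2$ then $m\ll M^2$ and we are done, so assume $b>2M^2$.

	For each $g$ being counted, write a shortest vector of $\Lambda_g$ as $p^i(\xi,\eta)$, with $\xi\in\cO_K$ not divisible by $p$.
	Then $|\xi|,|\eta|\le M/p^i$ and $\eta\equiv g\xi\bmod b/p^i$.
	Fix $i$, and let $p^j$ be the least power of $p$ exceeding $2(M/p^i)^2$.
	It divides $b/p^i$.
	If two elements $g,g'$ with this value of $i$ are congruent modulo $p^j$, then $\eta\xi'-\eta'\xi$ is divisible by $p^j$, and hence is zero.
	So the ratio $\eta/\xi$ takes $O((M/p^i)^2)$ values.
	There is a prime $\mathfrak p\mid p$ at which $\xi$ is a unit, and the ratio determines $g$ modulo the $\mathfrak p$-part of $b/p^i$.
	Each ratio therefore comes from $O(p^i)$ elements $g$.
	Summing over $i$ gives $O(M^2)$.

	Now suppose that $r=2$.
	We may assume that $M<m$.
	If $g$ and $\gamma^ig$ are both counted, then by multiplying their congruences we find non-zero $\xi,\eta\in\cO_K$ with $|\xi|,|\eta|\le M^2$ and $\eta\equiv\gamma^i\xi\bmod b$.
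	Since $m\ll\log b$, there is a fixed integer $Q$ with $|\gamma|^{m/Q}\le\sqrt b$.
	By Dirichlet's approximation theorem, there are integers $1\le d\le Q$ and $|j|\le m/Q$ with $di\equiv j\bmod m$.
	The number $\eta^d-\gamma^j\xi^d$ is divisible by $b$ and has size at most $2m^{2Q}\sqrt b$, so it is zero for large $s$.
	Hence $\gamma^j=(\eta/\xi)^d$, which implies $|j|\ll\log 2M$.
	This leaves $O(\log2M)$ possibilities for $i$ modulo $m$.
\end{proof}

\subsection{Correlations}

Let $\Phi\in\cS_f$ be a factorizable unit vector fixed by $\gamma$.
If $r\ge3$, assume that $\Phi_w=\Phi^\circ_w$ for $w\mid p$.
In either case, $\Phi_w=\Phi_w^\circ$ for all $w\mid b$ when $s$ is large.

The sum of the completions of $K$ at the primes dividing $\beta$ is isotropic for $B$.
We represent the elements of $X_0=\beta^{-1}\cO_K/\cO_K$ by vectors in this sum.
Then $\rho(x)\Phi$ is well defined for $x\in X_0$.
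The group $X_0$ has order $b^r$.
Let $X=X_0$ if $r=2$, and let $X$ be the set of generators of the $\cO_K$-module $X_0$ if $r\ge3$.
Put
\[
	F(x)=\Theta(f\otimes\rho(x)\Phi),\qquad
	F'(x)=\Theta(f\otimes\rho(x)t\Phi),\qquad
	C(g)=\Av_{x\in X}F(x)\overline{F'(gx)}.
\]
By (\ref{eqn:factor}) we have
\begin{equation}
	\label{eqn:mean}
	m\Av_{x\in X}P(\rho(x)\Phi)\,\overline{P(t\rho(x)\Phi)}=\sum_{g\in\Omega}C(g).
\end{equation}

\begin{lemma}
	\label{lem:weyl}
	We have $C(g)\ll H(g)^{-r}$, uniformly in $g\in\Omega$.
\end{lemma}

\begin{proof}
	The characteristic function of $X$ is a combination of a bounded number of characters of $X_0$, and $|X|\gg|X_0|$.
	It therefore suffices to bound the average $C'$ over $X_0$ of $F(x)\overline{F'(gx)}$ times a character.
	Weyl differencing gives
	\[
		|C'|^2\le\Av_{x\in X_0}\Big|\Av_{y\in X_0}F(y+x)\overline{F(y)}\cdot\overline{F'(gy+gx)}F'(gy)\Big|.
	\]
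	By (\ref{eqn:poisson}),
	\[
		F(y+x)\overline{F(y)}=\sum_{u\in K}\langle\rho(u)f,f\rangle\,\psi(B(u,y))\,\langle\rho(u)\rho(x)\Phi,\Phi\rangle .
	\]
	The last factor vanishes unless $u+x\in d^{-1}\hat\cO_K$, where $d$ is a fixed integer coprime to $b$.
	In that case $\xi=d\beta u$ is integral, and $u$ determines $x$.
	Expand the factor involving $F'$ in the same way, as a sum over $v$ with $v+gx\in d^{-1}\hat\cO_K$, and put $\eta=d\beta v$.
	These two conditions imply $\eta\equiv g\xi\bmod\beta$.
	The average of $\psi(B(u,y)-B(v,gy))$ over $y$ vanishes unless also $\eta\equiv g\xi\bmod\beta^*$.
	As $\langle\rho(u)f,f\rangle$ is rapidly decreasing, we obtain
	\[
		|C'|^2\ll b^{-r}\sum_{(\xi,\eta)\in\Lambda_g}\Big(1+\frac{|\xi|+|\eta|}{\sqrt b}\Big)^{-4r-1}.
	\]

	The lattice $\Lambda_g$ is an $\cO_K$-module of rank two and covolume $\asymp b^{2r}$.
	Its first $2r$ successive minima are therefore $\asymp H(g)$, and its last $2r$ are $\asymp H'$ for some $H'\ge H(g)$.
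	Minkowski's second theorem gives $H(g)H'\asymp b$, so $H(g)\ll\sqrt b\ll H'$.
	For $M\ge1$, the ball of radius $M\sqrt b$ thus contains $O(M^{4r}b^rH(g)^{-2r})$ lattice points.
	Summing dyadically gives $|C'|^2\ll H(g)^{-2r}$.
\end{proof}

\begin{lemma}
	\label{lem:main term}
	Fix $(\xi,\eta)\ne(0,0)$.
	Suppose that $s$ is large and that $(\xi,\eta)\in\Lambda_g$ for some $g\in\Omega$.
	Then $\tau=\eta/\xi$ lies in $T(\Q)$ and is a unit at the primes dividing $b$.
	Uniformly in such $g$, we have as $s\to\infty$
	\[
		C(g)=o(1)+\begin{cases}
			\langle\tau f,f\rangle\langle\tau\Phi,t\Phi\rangle&\text{if }g\equiv\tau\bmod b,\\
			0&\text{otherwise.}
		\end{cases}
	\]
\end{lemma}

\begin{proof}
	We have seen that $\xi\xi^*=\eta\eta^*$.
	If $r=2$, then $\xi$ and $\eta$ are coprime to $b$, and so $g\equiv\tau\bmod b$.
	If $r\ge3$, then $\tau\equiv g\bmod p$.
	This proves the first assertion.

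	Put $x'=(\tau^{-1}g-1)x$.
	Choose a fixed positive integer $d$ divisible by $\eta$, and by $p$ if $r\ge3$.
	Then $dx'=0$, the element $x'$ depends only on $x$ modulo $dX_0$, and $X$ is a union of cosets of $dX_0$.
	Since $\Theta$ is invariant under $\tau$, formula (\ref{eqn:poisson}) gives
	\[
		F(x)\overline{F'(gx)}=\sum_{u\in K}\langle\rho(u)f,\tau^{-1}f\rangle\,\psi(B(u,x))\,\langle\rho(u)\Phi,\rho(x')\tau^{-1}t\Phi\rangle .
	\]
	Only the $u$ in a fixed lattice contribute.
	Averaging over a coset of $dX_0$ removes the term $u$ unless $du\equiv0\bmod\beta^*$, and for a given $u\ne0$ this congruence eventually fails.
	By dominated convergence, only $u=0$ remains in the limit.
	That term vanishes unless $x'=0$, in which case it has the stated value.
	Finally, if $g\not\equiv\tau\bmod b$, then $r\ge3$ and $g\not\equiv\tau\bmod\beta$, so $x'\ne0$ for every generator $x$ of $X_0$.
\end{proof}

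By a diagonal argument we pass to a subsequence of $s$, independent of $\Phi$, along which each $\tau\in T(\Q)$ either eventually lies in $t\langle\gamma\rangle$ modulo $b$ or eventually does not.
Let $Y(t)$ be the set of $\tau$ which do.
We arrange the same with $1$ in place of $t$.
Then $Y(1)$ is a group containing $\gamma$, and $Y(t)$ is empty or a coset of $Y(1)$.

\begin{lemma}
	\label{lem:limit}
	The expression (\ref{eqn:mean}) tends to the absolutely convergent sum
	\[
		Q_t(\Phi)=\sum_{\tau\in Y(t)}\langle\tau f,f\rangle\langle\tau\Phi,t\Phi\rangle .
	\]
\end{lemma}

\begin{proof}
	By Lemmas~\ref{lem:count} and~\ref{lem:weyl}, the sum of $|C(g)|$ over $H(g)\ge M$ is $O(1/M)$, uniformly in $s$.
	Any finite subset of $Y(t)$ eventually reduces to distinct elements of $\Omega$, and Lemma~\ref{lem:main term} gives the limits of the corresponding terms.
	Taking $M=1$ proves absolute convergence.

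	Now fix $M$, and let the finite subset contain all elements of $Y(t)$ of the form $\eta/\xi$ with $\xi,\eta\in\cO_K$ and $|\xi|,|\eta|\le M$.
	The remaining $g$ with $H(g)\le M$ are bounded in number, and each contributes $o(1)$ by Lemma~\ref{lem:main term}.
	Letting $M\to\infty$ completes the proof.
\end{proof}

\subsection{The choice of test vectors}

We next choose $\Phi$ so as to isolate the units in $Q_t(\Phi)$.
This requires a variant of Chevalley's theorem on congruence subgroups of unit groups.

\begin{lemma}
	\label{lem:chevalley}
	Let $u$ lie in the closure $\bar\cE$ of $\cE$ in $T(\hat\Z)$.
	If $u_w=1$ at all but finitely many of the places $w$ which split in $K$, then $u=1$.
\end{lemma}

\begin{proof}
	Lift $u$ to the profinite completion of $\cE$.
	For each $j\ge1$ write $u=u_jy^j$ with $u_j\in\cE$.
	Then $u_j$ is a local $j$-th power at a set of primes of $K$ of density one.
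	By the Grunwald--Wang theorem \cite[\S IX.1]{NSW}, $u_j^2$ is a $j$-th power in $K$, and hence in $\cO_K^\times$.
	As $j$ is arbitrary, $u^2=1$.
	Thus $u=\pm1$, and the sign must be $+$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:torus}]
	Write $T(\hat\Z)=T'\times T''\times T_p$.
	Here $T_p$ is the factor at $p$ if $r\ge3$ and is trivial if $r=2$; the factor $T'$ comes from the other split places, and $T''$ from the non-split places.
	Call a character $\chi$ of $T(\hat\Z)$ \emph{admissible} if it is trivial on $\cE$ and on $T_p$, and its restriction to $T''$ occurs in $\cS_f$.
	By Lemma~\ref{lem:chevalley}, $\bar\cE$ injects into $T'$.
	Hence every character of $T''$ occurring in $\cS_f$ extends to an admissible character.

	Fix an admissible $\chi$.
	At each non-split place choose a unit eigenvector with character $\chi_w$, equal to $\Phi_w^\circ$ for almost all $w$.
	At a split place, $\cS_w$ is the Schwartz space of $K^+_w$, on which $T_w\cong(K_w^+)^\times$ acts by dilations twisted by a character.
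	So there is a unit eigenvector with character $\chi_w$ which is supported on the units.
	Its matrix coefficient vanishes outside the units of $T_w$.

	Let $\Sigma$ be a large finite set of primes, not containing $p$.
	Let $\Phi_\Sigma$ be the product of these eigenvectors at the non-split places and at the split places above $\Sigma$, and of the vectors $\Phi_w^\circ$ elsewhere.
	Let $\tau\in Y(t)$, and recall that $t^{-1}\tau$ is a unit at $p$.
	As $\Sigma$ grows, $|\langle\tau\Phi_\Sigma,t\Phi_\Sigma\rangle|$ does not increase.
	The inner product is eventually $\chi(t^{-1}\tau)$ if $t^{-1}\tau\in T(\hat\Z)$, and is eventually zero otherwise.
	We may therefore pass to the limit in Lemma~\ref{lem:limit} by dominated convergence.

	Put $\cE_1=Y(1)\cap\cE$.
	By (\ref{eqn:variance}) we get
	\[
		\lim_\Sigma Q_1(\Phi_\Sigma)=2l\cdot[\cE_1:\langle\gamma\rangle]>0,
	\]
	and so $P\ne0$.

	Suppose that $P\circ t=\epsilon P$.
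	Then $\epsilon\ne0$, and $Q_t=\bar\epsilon\,Q_1$ by (\ref{eqn:mean}).
	It follows that $Y(t)\cap tT(\hat\Z)$ is non-empty, and is therefore a coset $\tau_0\cE_1$.
	Put $u=t^{-1}\tau_0$.
	Using (\ref{eqn:variance}) again, we have
	\[
		\lim_\Sigma Q_t(\Phi_\Sigma)=\chi(u)\cdot2l\cdot[\cE_1:\langle\gamma\rangle].
	\]
	Thus $\chi(u)=\bar\epsilon$ for every admissible $\chi$.

	We may multiply $\chi$ by any character of $T'$ which is trivial on $\cE$.
	So the $T'$-component of $u$ lies in the image of $\bar\cE$.
	After multiplying $u$ by an element of $\bar\cE$, we may assume that this component is $1$.
	The $T''$-component then acts on $\cS_f$ as a scalar.
	It commutes with every $\rho(x)$, and must also be $1$.
	We have shown that $t\in T(\Q)\,\bar\cE\,T_p$.

	If $r\ge3$, repeat the argument with a second prime $p'$.
	The resulting elements of $T_p$ and $T_{p'}$ have quotient in $\bar\cE$, so both are trivial by Lemma~\ref{lem:chevalley}.
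	In all cases $t\in T(\Q)\,\bar\cE=T(\Q)\,\overline{\langle\gamma\rangle}$.
\end{proof}

\section{Conjugacy separability}
\label{sec:conclusion}

We return to the elements $\gamma_1$, $\gamma_2$ and $k$ of Section~\ref{sec:background}.

\subsection{Loxodromic elements}

\begin{proposition}
	\label{prop:loxodromic}
	If $\gamma_1$ is loxodromic, then $\gamma_1$ and $\gamma_2$ are conjugate in $\Gamma$.
\end{proposition}

\begin{proof}
	Choose $j>0$ so that Section~\ref{sec:periods} applies to $\gamma=\gamma_1^j$, and put $\gamma'=\gamma_2^j$.
	These two elements have the same characteristic polynomial.
	Let $V=V_0'\perp V_1'$ and $\theta'\in K^+$ be the data attached to $\gamma'$.

	We first show that $\gamma$ and $\gamma'$ are conjugate in $\U(V)(\Q)$.
	The spaces $V_1$ and $V_1'$ are positive definite, and $k$ identifies them at every finite place.
	They are isometric by the Hasse principle for Hermitian forms.
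	Similarly $\theta/\theta'$ is a local norm from $K$ at every finite place of $K^+$, and is positive at the real places.
	It is a global norm by the Hasse norm theorem, so there is a $K$-linear isometry $V_0\to V_0'$.
	This gives $g\in\U(V)(\Q)$ with $g\gamma g^{-1}=\gamma'$.

	The element $g^{-1}k$ commutes with $\gamma$, so it has the form $(t,t_1)\in T(\A_f)\times\U(V_1)(\A_f)$.
	By Lemma~\ref{lem:period} and (\ref{eqn:equivariance}), it preserves the functional (\ref{eqn:factor}).
	The first factor of that functional is non-zero by Proposition~\ref{prop:torus}.
	By (\ref{eqn:poisson}), the second factor satisfies
	\[
		\Theta(1\otimes\Phi_1)\,\overline{\Theta(1\otimes\Phi_1')}
		=\sum_{v\in V_1}e^{-\pi c\,h(v,v)/2}\,\langle\rho(v)\Phi_1,\Phi_1'\rangle ,
	\]
	so it is non-zero as well.
	Hence $t$ and $t_1$ preserve their respective factors up to scalars.

	It follows that $t_1$ preserves, up to a scalar, a measure on $V_1(\A_f)$ whose set of atoms is exactly $V_1$.
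	Therefore $t_1$ is rational.
	Proposition~\ref{prop:torus} gives $t\in T(\Q)\,\overline{\langle\gamma\rangle}$.
	We conclude that $k=\delta a$, where $\delta$ is rational and $a$ lies in the closure of $\langle\gamma_1\rangle$.
	Then $\delta\in\bar\Gamma$, so $\delta\in\Gamma$, and $\gamma_2=\delta\gamma_1\delta^{-1}$.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:elements}]
	The element is loxodromic or has a horizontal power.
	Apply Proposition~\ref{prop:loxodromic} or Proposition~\ref{prop:horizontal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Since $q\ge3$, no element of $\Gamma(q)$ has a non-trivial root of unity as an eigenvalue.
	Every element other than the identity is therefore loxodromic, horizontal or vertical.
	The first two cases are covered by Theorem~\ref{thm:elements}, and the third by Proposition~\ref{prop:vertical}.
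	The identity is conjugacy distinguished because $\Gamma(q)$ is residually finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
	We may replace $\gamma$ by a power.
	If $\gamma$ is loxodromic, we have just seen that the functional (\ref{eqn:factor}) is non-zero.
	If $\gamma$ is horizontal, apply Lemma~\ref{lem:cusp} with $w=w(\gamma)$ and with $\phi$ the characteristic function of $M\hat L$, where $L$ is any lattice and $M$ is large.
	The term $v=0$ dominates, so $I_w\ne0$, and therefore $P_\gamma\ne0$ by (\ref{eqn:constant term}).

	In both cases there is an $\alpha\in\cA$ with $P_\gamma(\alpha)\ne0$.
	If $\Delta$ fixes $\alpha$, then a generator of $\Delta\cap\langle\gamma\rangle$ has infinite order in the abelianization of $\Delta$.
	This abelianization is finitely generated, so the required homomorphism exists.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BW}
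A. Borel and N. Wallach,
\emph{Continuous cohomology, discrete subgroups, and representations of reductive groups},
2nd ed., Amer. Math. Soc., 2000.

\bibitem{Banff}
K.-U. Bux, D. W. Morris, G. Prasad and A. Rapinchuk (eds.),
\emph{Arithmetic Groups (Banff, Alberta, April 14--19, 2013)},
arXiv:1309.5125; report by P. Zalesskii, Profinite topology on arithmetic groups.

\bibitem{CRZ}
S. Chagas, \'A. del R\'io and P. Zalesskii,
Arithmetic lattices of $\SO(1,n)$ and units of group rings,
arXiv:2302.09375.

\bibitem{CZ}
S. C. Chagas and P. A. Zalesskii,
Bianchi groups are conjugacy separable,
\emph{J. Pure Appl. Algebra} 214 (2010).

\bibitem{Formanek}
E. Formanek,
Conjugate separability in polycyclic groups,
\emph{J. Algebra} 42 (1976).

\bibitem{GR}
S. Gelbart and J. Rogawski,
$L$-functions and Fourier--Jacobi coefficients for the unitary group $\U(3)$,
\emph{Invent. Math.} 105 (1991).

\bibitem{Hill}
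R. M. Hill,
Residual finiteness and cuspidal cohomology of Picard modular surfaces,
arXiv:2609.07639.

\bibitem{Kazhdan}
D. Kazhdan,
Some applications of the Weil representation,
\emph{J. Analyse Math.} 32 (1977).

\bibitem{KM}
S. Kudla and J. Millson,
The theta correspondence and harmonic forms I,
\emph{Math. Ann.} 274 (1986).

\bibitem{NSW}
J. Neukirch, A. Schmidt and K. Wingberg,
\emph{Cohomology of number fields},
2nd ed., Springer, 2008.

\bibitem{Rem}
V. N. Remeslennikov,
Conjugacy in polycyclic groups,
\emph{Algebra i Logika} 8 (1969).

\bibitem{Ro84}
D. Rohrlich,
On $L$-functions of elliptic curves and anticyclotomic towers,
\emph{Invent. Math.} 75 (1984).

\bibitem{Ro89}
D. Rohrlich,
Nonvanishing of $L$-functions for $\mathrm{GL}(2)$,
\emph{Invent. Math.} 97 (1989).

\bibitem{Shimura}
G. Shimura,
Automorphic forms and the periods of abelian varieties,
\emph{J. Math. Soc. Japan} 31 (1979).

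\bibitem{Stebe}
P. Stebe,
Conjugacy separability of groups of integer matrices,
\emph{Proc. Amer. Math. Soc.} 32 (1972).

\bibitem{ST}
M. Stover and D. Toledo,
Residually finite lattices in $\widetilde{\mathrm{PU}}(2,1)$ and fundamental groups of smooth projective surfaces,
arXiv:2105.12772.

\bibitem{Sullivan}
D. Sullivan,
On the intersection ring of compact three manifolds,
\emph{Topology} 14 (1975).

\bibitem{Weil}
A. Weil,
Sur certains groupes d'op\'erateurs unitaires,
\emph{Acta Math.} 111 (1964).

\end{thebibliography}

\end{document}
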